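# Three-dimensional matching below 4/3, and the optimal constant for submodular maximization over $k$ matroids

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic polynomial-time algorithm for 3-dimensional matching and 3-set packing with approximation ratio $4/3-\delta$, for an absolute constant $\delta>0$. The best previous ratio, $4/3+\varepsilon$, dates from 2013 and is the limit of standard local search. We also give a $(k/4+o(k))$-approximation for maximizing a monotone submodular function over the intersection of $k$ matroids, and more generally over a $k$-matchoid. The best previous ratio was $k/2+o(k)$, and the constant $1/4$ is optimal.

## 1. Introduction

In *$k$-set packing* we are given a family $E$ of sets of size at most $k$. We seek a largest, or heaviest, *packing*, meaning a subfamily of pairwise disjoint sets. The $k$-partite case is *$k$-dimensional matching*.

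A *$k$-matchoid* on $E$ is a family of matroids $M_i$ on subsets $E_i\subseteq E$, with each element in at most $k$ of the $E_i$. A set $S$ is *feasible* if every $S\cap E_i$ is independent in $M_i$. This includes both $k$-set packing and the intersection of $k$ matroids. Matroids and submodular functions are given by oracles.

Taziki and Zenklusen [15] obtained the ratio $0.4226k+O(\log k)$ for weighted $k$-set packing. Hajiaghayi and Mittal [7] and Hu, Ma, Wu, Zhang and Chen [8] then obtained $k/4+o(k)$ and proved the constant optimal. The algorithm of [7] also handles linear objectives over $k$-matchoids. These results leave two classical cases open.

**Small $k$.** For unit weights, Hurkens and Schrijver [9] obtained $k/2+\varepsilon$. The ratio $(k+1)/3+\varepsilon$ was reached in quasi-polynomial time by Cygan, Grandoni and Mastrolilli [3], and in polynomial time by Cygan [2] and by Fürer and Yu [6]. Local search cannot do better even with swaps of size $O(|E|^{1/5})$ [6]. The bound $k/4+O(\sqrt k)$ of [7] is an improvement only for large $k$. For 3-dimensional matching, one of Karp's 21 problems, the best ratio has remained $4/3+\varepsilon$.

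> **Theorem 1.** For every $k\ge3$ there are $\delta_k>0$ and a deterministic polynomial-time $\left(\frac{k+1}3-\delta_k\right)$-approximation for unweighted $k$-set packing. In particular, 3-dimensional matching can be approximated within a constant smaller than $4/3$.

**Submodular objectives.** For a monotone submodular function and $k$ matroids, Fisher, Nemhauser and Wolsey [5] proved the ratio $k+1$ in 1978. This was improved to $k+\varepsilon$ by Lee, Sviridenko and Vondrák [11], to about $0.819k$ by Feldman and Ward [4], and to $k/2+o(k)$ by Singer and Thiery [14]. Even for $k$-set packing constraints, the best leading constant was $1/2$ (Ward [16]).

> **Theorem 2.** For every $\varepsilon>0$ and all $k\ge k_0(\varepsilon)$ there is a randomized polynomial-time algorithm for maximizing a nonnegative monotone submodular function over a $k$-matchoid which achieves ratio $(1/4+\varepsilon)k$ with probability at least $2/3$. The degree of the polynomial depends only on $\varepsilon$.

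Theorem 2 determines the leading constant. For large $k$, the ratio $k/(4+\varepsilon)$ is impossible already for unweighted $k$-dimensional matching unless $\mathrm{NP}\subseteq\mathrm{BPP}$. It is impossible unconditionally for $k$ matroids with polynomially many independence queries [7, Theorems 1.3 and 1.5].

Our $\delta_k$ is extremely small, and we do not optimize it. Theorem 2 does not cover non-monotone functions or matroid $k$-parity. Sections 2 and 3 prove the two theorems. They are independent and use separate notation.

## 2. Proof of Theorem 1

A local optimum whose ratio is close to $(k+1)/3$ shares almost no pairs of points with the optimum. We can therefore forbid its pairs and search again, any constant number of times. (Searching again outside a local optimum goes back to Berman and Fürer [1].)

If every run is nearly tight, the average of the runs is a fractional packing with small codegrees. The Rödl nibble [12, 10] rounds such a packing almost without loss. We gain by taking the *first* nibble from an optimal LP solution instead.

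Fix $k\ge3$, and pad the sets with private points so that all have size $k$.

### 2.1 Nearly tight local optima avoid the pairs of the optimum

An *improving set* for a packing $A$ is a packing $X\subseteq E\setminus A$ that meets fewer than $|X|$ members of $A$. Its *pathwidth* is that of the bipartite intersection graph between $X$ and those members.

Cygan [2, Theorem 3.6] shows how to find an improving set of size at most $r$ and pathwidth at most $p$, if one exists, in deterministic time $2^{O(rk)}|E|^{O(p)}$. Call $A$ *$c$-optimal* if there is none for $r=c\log_2(|E|+2)$ and $p=c$. For fixed $c$, a $c$-optimal packing can thus be computed in polynomial time.

The next lemma is a version of Cygan's tree-growing argument.

**Lemma 3.** Fix $R$ and $\varepsilon>0$. Let $G$ be an $n$-vertex graph of maximum degree at most $k$, and let $H$ be a nonempty subgraph with $|E(H)|\ge(1+\varepsilon)|V(H)|$. Then $H$ has a subgraph $K$ with more edges than vertices such that the radius-$R$ ball around $K$ in $G$ has $O(\log n)$ vertices and induces a graph of pathwidth $O(1)$.

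*Proof.* Take $H$ vertex-minimal. Then every $S\subseteq V(H)$ is incident with at least $(1+\varepsilon)|S|$ edges of $H$. Let $C=k^{2R+4}$, which bounds the size of a ball of radius $2R+3$ in $G$. Choose an integer $b$ with $C(1+\varepsilon/2)^{-b}\le\varepsilon/2$.

Let $S_0$ consist of one vertex of $H$, the root, and put $S_j=\emptyset$ for $j<0$. Given $S_j$, let $H_j$ be the connected graph formed by the edges of $H$ incident with $S_j$. Stop if $H_j$ has more edges than vertices.

Otherwise $H_j$ has at least $\varepsilon|S_j|$ vertices outside $S_j$. Form $S_{j+1}$ by adding those at $G$-distance more than $2R+3$ from $S_{j-b}$. By induction, at most $C|S_{j-b}|\le\varepsilon|S_j|/2$ vertices are excluded, so $|S_{j+1}|\ge(1+\varepsilon/2)|S_j|$. Hence we stop at some $j=O(\log n)$.

The *level* of a vertex of $S_j$ is the step at which it was added. Two vertices of $S_j$ within $G$-distance $2R+3$ have levels differing by at most $b$.

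Form a spanning tree of $H_j$ by joining each non-root vertex of $S_j$ to a neighbour of lower level, and each other vertex to a neighbour in $S_j$. There are at least two non-tree edges. Let $K$ consist of two of them and the tree paths from their ends to the root. Then $K$ has more edges than vertices. The set $K'=V(K)\cap S_j$ has at most four vertices per level, and every vertex of $K$ is within distance one of $K'$.

Let the $t$-th bag be the radius-$(R+1)$ ball around the vertices of $K'$ with level in $[t,t+b]$. The bags have bounded size. By the property of levels, adjacent vertices in their union share a bag, and the bags containing a given vertex are consecutive. This is the required path decomposition. ∎

We now follow the peeling argument of [3, 2], keeping track of one extra term.

**Lemma 4.** For every integer $1/\varepsilon\ge3$ there is $c$ with the following property. Let $A$ be $c$-optimal and let $\mathcal O$ be any packing. Let $d$ be the number of members of $A$ that share at least two points with some member of $\mathcal O$. Then
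$$3|\mathcal O|+d\le(k+1+5\varepsilon)|A|.$$

*Proof.* Let $G$ be the bipartite intersection graph between $A_0=A\setminus\mathcal O$ and $B_0=\mathcal O\setminus A$. Its degrees are at most $k$, and no member of $B_0$ meets $A\setminus A_0$.

For $0\le i\le1/\varepsilon$, let $B_i^j$ be the set of members of $B_i$ with exactly $j$ neighbours in $A_i$. Obtain $(A_{i+1},B_{i+1})$ by removing each $a\in A_i$ that has a neighbour in $B_i^1$, together with one such neighbour, its *partner*.

For $X\subseteq B_i$, form $\bar X$ by repeatedly adding the partners of neighbours in $A_0\setminus A_i$. The other neighbours of the partner of $a$ were removed before $a$. Therefore $\bar X\cup N(\bar X)$ lies within distance $2i+1$ of $X$, and
$$|\bar X|-|N(\bar X)|=|X|-|N(X)\cap A_i|.\tag{1}$$

For large $c$ it follows that $B_i^0=\emptyset$, and that distinct members of $B_i^1$ have distinct neighbours in $A_i$. Otherwise (1) would give an improving set of bounded size. Round $i$ thus removes $|B_i^1|$ members of $A$, so some $i\le1/\varepsilon$ has $|B_i^1|\le\varepsilon|A|$. Fix this $i$.

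Suppose that $|B_i^2|>(1+3\varepsilon)|A_i|$. Then $H=G[A_i\cup B_i^2]$ has $2|B_i^2|\ge(1+\varepsilon)|V(H)|$ edges. Apply Lemma 3 with $R=2/\varepsilon+1$, and let $X$ consist of the members of $B_i^2$ of degree two in $K$. Deleting the other members of $B_i^2$ from $K$ leaves more edges than vertices, so $|X|>|N(X)\cap A_i|$. Then $\bar X$ is an improving set of logarithmic size and bounded pathwidth, a contradiction for large $c$.

Put $r=|A\setminus A_i|=|\mathcal O\setminus B_i|$. At least $d-r$ members of $A_i$ have degree at most $k-1$. Counting the edges between $A_i$ and $B_i$ gives
$$3|B_i|\le k|A_i|-(d-r)+2|B_i^1|+|B_i^2|\le(k+1)|A_i|-d+r+5\varepsilon|A|.$$
Add $3r$ to both sides and use $4r\le(k+1)r$. ∎

### 2.2 Nibbling from one fractional packing while preserving another

For $y\in\mathbb Q_{\ge0}^E$ write
$$|y|=\sum_ey_e,\qquad y(v)=\sum_{e\ni v}y_e,\qquad y(uv)=\sum_{e\ni u,v}y_e.$$
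We call $y$ a *fractional packing* if $y(v)\le1$ for all points $v$. Its *codegree* is $\max_{u\ne v}y(uv)$. The next lemma assumes nothing about the codegree of $x$.

**Lemma 5.** Let $0<\gamma\le1/(2k)$ and $\lambda\ge0$ be rational. Let $x,y$ be fractional packings, where $y$ has codegree at most $\theta=\gamma^4/k^2$. In deterministic polynomial time we can find a packing $M\subseteq\operatorname{supp}x$ and a fractional packing $y'\le2y$, supported on sets disjoint from all members of $M$, such that
$$|M|+\lambda|y'|\ge\gamma(1-k\gamma)|x|+\lambda(1-\gamma-2\gamma^2)|y|.$$

*Proof.* Activate each $e\in E$ independently with probability $\gamma x_e$. Also activate each singleton $\{v\}$ independently, with a probability in $[0,\gamma]$ chosen so that $v$ lies in no activated set with probability exactly $1-\gamma$. In that event $v$ *survives*. The activation probabilities of the sets through a point sum to at most $2\gamma$.

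Let $M$ consist of the activated members of $E$ that meet no other activated member of $E$. Let $Z_1$ be the number of activated members of $E$ minus the number of ordered pairs of distinct, intersecting ones. Then
$$|M|\ge Z_1,\qquad \mathbb EZ_1\ge\gamma(1-k\gamma)|x|.$$

Let $p_e\ge1-k\gamma\ge1/2$ be the probability that all points of $e$ survive. Put $Y_e=(1-\gamma)y_e/p_e$ if they do, and $Y_e=0$ otherwise. Then $Y\le2y$ and $\mathbb E|Y|=(1-\gamma)|y|$.

Condition on $v$ surviving. The mean of $Y(v)$ is then $y(v)$, and the activations of sets avoiding $v$ remain independent. Switching the activation of such a set $c$ changes $Y(v)$ by at most $2\sum_{u\in c}y(uv)\le2k\theta$. By the Efron–Stein inequality, the conditional variance of $Y(v)$ is at most
$$2k\theta\sum_{c\not\ni v}\Pr[c\text{ is activated}]\cdot2\sum_{u\in c}y(uv)\le8k\gamma\theta(k-1)y(v)\le4k\theta\,y(v).$$

Decrease coordinates of $Y$ until $Y(v)\le1+\gamma^2$ for all $v$, and multiply the result by $1-\gamma^2$ to get $y'$. The first step loses at most $\sum_v(Y(v)-1-\gamma^2)^+$. Since $(t-\gamma^2)^+\le t^2/(4\gamma^2)$,
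$$|y'|\ge Z_2:=(1-\gamma^2)|Y|-\frac1{4\gamma^2}\sum_{v\text{ survives}}(Y(v)-y(v))^2.$$
As $\sum_vy(v)=k|y|$, we obtain $\mathbb EZ_2\ge(1-\gamma-2\gamma^2)|y|$.

Finally, $Z_1+\lambda Z_2$ is a linear combination of polynomially many products of activation indicators and their complements. The method of conditional expectations finds an outcome at least as good as its mean. ∎

Iteration gives an algorithmic form of the fractional nibble theorem [10].

**Corollary 6.** For every $\eta>0$ there is $\theta(\eta)>0$ with the following property. Given a fractional packing $y$ of codegree at most $\theta(\eta)$, we can find a packing of size at least $(1-\eta)|y|$ in its support, in deterministic polynomial time.

*Proof.* Put $\lambda_0=0$ and $\lambda_{j+1}=\gamma(1-k\gamma)+(1-\gamma-2\gamma^2)\lambda_j$. Apply Lemma 5 with $x=y$ and $\lambda=\lambda_j$. By induction, codegree at most $2^{-j}\gamma^4/k^2$ suffices to find a packing of size at least $\lambda_j|y|$. The sequence $\lambda_j$ tends to $(1-k\gamma)/(1+2\gamma)$. Choose $\gamma$ small and then $j$ large. ∎

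### 2.3 The algorithm

Set $\rho=(k+1)/3$, $\gamma=1/(12k)$ and $\eta=\gamma/24$. Choose an integer $T$ with $1/T\le\min\{\gamma^4/k^2,\theta(\eta)/2\}$. Put $\varepsilon=\eta/(3(2k)^T)$, and take $c$ from Lemma 4.

1. Set $E_1=E$. For $t=1,\dots,T$, compute a packing $A_t$ that is $c$-optimal in $E_t$. Let $E_{t+1}$ consist of the sets of $E_t$ that share at most one point with each member of $A_t$.
2. Let $y=\frac1T\sum_t\mathbf 1_{A_t}$, and let $x$ be a maximum fractional packing of $E$. Apply Lemma 5 with $\lambda=1-\eta$ to get $M$ and $y'$. Round $y'$ to a packing $M'$ by Corollary 6.
3. Return the largest of $A_1,\dots,A_T$ and $M\cup M'$.

A pair of points contained in a member of $A_t$ lies in no member of $E_{t+1}$. So $y$ has codegree at most $1/T$, and Step 2 is valid.

Let $\mathcal O$ be an optimal packing and $\nu=|\mathcal O|$. We show that the output has size at least $(1+\varepsilon)\nu/\rho$. We may assume that every $A_t$ is smaller than this. Then
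$$(k+1+5\varepsilon)|A_t|\le3(1+\tfrac54\varepsilon)(1+\varepsilon)\nu\le(3+9\varepsilon)\nu.$$

Put $\mathcal O_t=\mathcal O\cap E_t$ and $\sigma_t=\nu-|\mathcal O_t|+3\varepsilon\nu$. Lemma 4, applied to $A_t$ and $\mathcal O_t$, gives $d\le3\sigma_t$. Each of these $d$ sets eliminates at most $k/2$ members of $\mathcal O_t$, so $\sigma_{t+1}\le2k\sigma_t$. Since $\sigma_1=3\varepsilon\nu$, we have $\sigma_t\le\eta\nu$ for all $t\le T$. Lemma 4 also gives
$$\rho|A_t|\ge\frac{|\mathcal O_t|}{1+5\varepsilon/4}\ge\nu-\sigma_t\ge(1-\eta)\nu.$$

Thus $|y|\ge(1-\eta)\nu/\rho$, while $|x|\ge\nu\ge\frac43\nu/\rho$. Using $2\gamma^2\le\gamma/18$, we conclude that
$$|M\cup M'|\ge\Big(\frac{11}9\gamma+(1-\eta)^2\Big(1-\frac{19}{18}\gamma\Big)\Big)\frac\nu\rho\ge\Big(1+\frac\gamma{12}\Big)\frac\nu\rho\ge(1+\varepsilon)\frac\nu\rho .$$
This proves Theorem 1. ∎

## 3. Proof of Theorem 2

We use several ideas of Hajiaghayi and Mittal [7]: gaps between weight classes, a quadratic potential, the graph of parallel elements, random offers, and contraction of dependent samples. Our offers are stars with one centre, as in [15, 8].

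A submodular objective creates a further obstacle. Stars consist of correlated elements, so different stars may duplicate each other's value even when all marginals are small. We use nested online learning to find a distribution of stars for which this rarely happens. We also give a one-step proof that cheap stars exist, in place of the iterated descent of [7].

**Conventions.** Throughout, $1/\varepsilon\ge10$ is an integer, and $O(\varepsilon)$ hides absolute constants. We may assume that $f(\emptyset)=0$ and that every element belongs to some matroid. The rank function of $M_i$ is $r_i$. A contraction $M_i/F$ is viewed as a matroid on $E_i$ in which the elements of $F$ are loops. A *class* is a parallel class of non-loops. We write $h(X\mid S)=h(X\cup S)-h(S)$.

Let $h$ be monotone submodular with $h(\emptyset)=0$, let $\mathcal O$ be an ordered set, and let $S$ be any set. Put $u_o=h(o\mid\mathcal O_{<o})$ and $\Delta_o=u_o-h(o\mid\mathcal O_{<o}\cup S)$. Submodularity and telescoping give
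$$\Delta_o\ge0,\qquad\sum_{o\in\mathcal O}\Delta_o\le h(S),\qquad h(P\mid S)\ge\sum_{o\in P}(u_o-\Delta_o)\quad(P\subseteq\mathcal O).\tag{2}$$

### 3.1 Reduction to bounded weights

**Proposition 7.** Fix $\varepsilon$ and an integer $B$, and let $k$ be sufficiently large. Supp, we are given:

- a $k$-matchoid;
- weights $w_e=s_e^2$, with rational $s_e\in[1,B]$;
- a monotone submodular $g$ with $0\le g(X)\le w(X)$ for all $X$.

Call a set $X$ *full* if it is feasible and $g(X)=w(X)$. Let $\mathcal O$ be a heaviest full set. There is a randomized polynomial-time algorithm that returns a feasible $I$ with $g(I)\ge(1-\varepsilon)w(I)$ such that, with probability at least $1/2$,
$$w(I)\ge(4-O(\varepsilon))\,w(\mathcal O)/k.\tag{3}$$

*Proof of Theorem 2 from Proposition 7.* Scale $f$ so that the best feasible singleton has value 1. Order an optimal solution $\mathcal O$, and let $u_o=f(o\mid\mathcal O_{<o})$. Ignore elements with $u_o<\varepsilon/|E|$. For the others, round $(1-\varepsilon)u_o$ down to an even power $w_o$ of $1+\varepsilon$. The possible *labels* $w_o$ lie in $[\varepsilon/(2|E|),1]$.

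Discard the labels in the intervals $(\varepsilon^{j+1},\varepsilon^j]$ with $j\equiv j_0\pmod{1/\varepsilon}$. We try every $j_0$. For one of them, the retained $w_o$ sum to at least $(1-O(\varepsilon))f(\mathcal O)$. The retained labels form blocks. Within a block their ratio is bounded in terms of $\varepsilon$, and consecutive blocks are separated by a factor $1/\varepsilon$.

Process the blocks from heaviest to lightest. Let $S_b$ be the solution built before block $b$. Take as elements the pairs $(e,w)$ with $e\notin S_b$ and $w$ a label in the block. Contract $S_b$ in all matroids, make copies of the same element parallel, and define
$$g(X)=\min_{X'\subseteq X}\big\{f(X'\mid S_b)+w(X\setminus X')\big\},$$
where $f$ ignores labels. This function is monotone submodular and can be evaluated by submodular minimization [13, Chapters 44–45].

After rescaling, apply Proposition 7 and add its output $I_b$ to the solution. By repetition we can make all calls succeed with probability at least $2/3$. Let $S$ be the final solution and $Z=\sum_bw(I_b)$. Then $f(S)\ge(1-\varepsilon)Z$.

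Apply (2) to $f$ and $S$. The elements with $\Delta_o>\varepsilon u_o$ have total $u$-value at most $f(S)/\varepsilon$, and we ignore them too. By matroid augmentation, deleting at most $k|S_b|$ of the remaining optimal elements of block $b$ makes their union with $S_b$ feasible. By (2), the resulting labelled set is full for that call.

The gaps between blocks bound the total weight of these deletions by $kZ(\varepsilon+\varepsilon^2+\cdots)\le2\varepsilon kZ$. Therefore
$$Z\ge\frac{4-O(\varepsilon)}k\Big((1-O(\varepsilon))f(\mathcal O)-\frac{f(S)}\varepsilon-2\varepsilon kZ\Big).$$
For $k\ge\varepsilon^{-2}$ this gives $f(S)\ge(4-O(\varepsilon))f(\mathcal O)/k$. Rescaling $\varepsilon$ proves the theorem. ∎

The rest of the paper proves Proposition 7. Subsets of a full set are full, by subadditivity. Let $n=|\mathcal O|$. If $n<k$, the heaviest full set of size at most four satisfies (3), and we find it by enumeration.

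So assume $n\ge k$. By trying all possibilities, we may assume that we know $n$ and $\omega=\lfloor w(\mathcal O)\rfloor$. The vector $\mathbf 1_{\mathcal O}$ belongs to
$$\mathcal X=\{x\in[0,1]^E:\ x(E)=n,\ \ w\cdot x\ge\omega,\ \ x(S)\le r_i(S)\text{ for all }i\text{ and }S\subseteq E_i\}.$$

### 3.2 The conflict graph and offers

Fix $x\in\mathcal X$. A *background* is a family $F=(F_i)$ with $F_i\subseteq E_i$. Its size is $\|F\|=\sum_i|F_i|$.

A class is *light* if its $x$-mass is at most $1+\varepsilon$. An element is *$F$-bad* if in some $M_i/F_i$ it is a loop or belongs to a class that is not light. Suppose the elements that are bad because of $M_i$ have mass $b_i$. Their rank in $M_i$ is at most $|F_i|+b_i/(1+\varepsilon)$, and it is at least $b_i$. Hence
$$x(\{F\text{-bad elements}\})\le2\|F\|/\varepsilon.\tag{4}$$

Let $V$ be the set of elements that are not $F$-bad and have $x_e\ge1/|E|$. For $e,u\in V$, write $e\sim u$ if they lie in a common class of some $M_i/F_i$. In particular, $e\sim e$. The neighbourhoods in this graph satisfy $x(N(e))\le(1+\varepsilon)k$.

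A *centre* is an element of $V$ or an extra symbol $*$. We set $N(*)=V$ and $x_*=k$.

An *offer* is a random pair $(v,A)$, where $v$ is a centre and $A\subseteq N(v)$ has at most $\ell$ elements, such that
$$\Pr[\text{the centre is }v\text{ and }e\in A]\le\frac{\ell x_vx_e}{3kn}\qquad(e\in N(v)).\tag{5}$$
Its *deficit* is the total slack in these inequalities. Summing over $v$ gives
$$\Pr[e\in A]\le\ell x_e/n.\tag{6}$$

### 3.3 Rounding a stream of offers

Put $\xi=x/k$. For $z\in\mathbb R_{\ge0}^V$ define
$$\Phi(z)=2\sum_es_ez_e-\sum_{e\sim u}z_ez_u-\varepsilon\sum_e\frac{z_e^2}{\xi_e},$$
where sums over $e\sim u$ are over ordered pairs. We start at $z_e=s_e\xi_e$. Since $2s_es_u\le w_e+w_u$, the initial potential is at least $(1-2\varepsilon)\sum_{e\in V}w_e\xi_e$.

Write
$$D_e=z(N(e)),\qquad p_e=\varepsilon z_e/\xi_e,\qquad t_e=D_e+p_e,$$
so that $\partial_e\Phi=2(s_e-t_e)$. Call $z$ *stable* if $|t_e-s_e|\le\varepsilon$ on its support.

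We keep $z_e$ an integer multiple of $a_e=\varepsilon s_e\xi_e/B$. If a positive coordinate violates stability, changing it by $\pm a_e$ raises $\Phi$ by at least $2\varepsilon a_e-a_e^2(1+\varepsilon/\xi_e)\ge\varepsilon a_e$. Also $\Phi\le B^2n/(\varepsilon k)$. So we can *stabilize* $z$ in polynomial time without decreasing $\Phi$ or enlarging the support.

A nonempty $Q\subseteq\operatorname{supp}z$ is *cheap* if setting $z$ to zero on $N(Q)$ lowers $\Phi$ by at most $(1/4+6\varepsilon)w(Q)$.

**Lemma 8.** There are $\ell$ and $\rho\in(0,1)$, depending only on $\varepsilon$ and $B$, with the following property. If $z$ is stable and $\Phi(z)\ge\varepsilon n/k$, then an offer of deficit at most $\rho$ contains a cheap set with probability at least $\rho$.

*Proof.* Sums over elements are restricted to the support of $z$, where $1/2\le t_e\le2B$. Zeroing $z$ on a set $U$ lowers $\Phi$ by exactly
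$$2\sum_{u\in U}z_u(s_u-t_u)+c(U),\qquad\text{where}\quad c(U)=\sum_{\substack{u,u'\in U\\u\sim u'}}z_uz_{u'}+\sum_{u\in U}z_up_u.$$
For $U=N(Q)$, the first term is at most $2\varepsilon\sum_{e\in Q}D_e\le3\varepsilon w(Q)$. It suffices to find $Q$ with $c(N(Q))<(1/4+3\varepsilon)w(Q)$.

*Step 1: the cost outside the centre's neighbourhood averages to $1/4$.* Put $C_v=N(v)$ for $v\in V$, and $C_*=\emptyset$. Put $z_*=\varepsilon/(2B)$, and define
$$D_{eu}=z(N(e)\cap N(u)),\qquad c(v,e)=\sum_{u\in N(e)\setminus C_v}z_u(D_{eu}+p_u),\qquad h_e=\frac{\exp(3p_e)}{t_e}.$$
By the AM–GM inequality,
$$\sum_{v\in N(e)}z_vc(v,e)=\sum_{u\in N(e)}z_u(D_e-D_{eu})(D_{eu}+p_u)\le\frac14\sum_{u\in N(e)}z_u(D_e+p_u)^2.$$

We claim that
$$\sum_{e\sim u}z_ez_uh_e\big[(D_e+p_u)^2-t_e^2\big]\le0.$$
Pair $(e,u)$ with $(u,e)$, and suppose $d=p_u-p_e\ge0$. The two terms sum to $z_ez_ud$ times
$$\exp(3p_e)(2+d/t_e)-\exp(3p_u)(2-d/t_u).$$
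This is nonpositive, because $d\le t_u$ and $t_e,t_u\ge1/2$ give
$$\frac{2+d/t_e}{2-d/t_u}\le(1+d)(1+2d)\le\exp(3d).$$

Now use $t_e^2\le(1+3\varepsilon)w_e$ and $z_*c(*,e)\le\varepsilon D_e$. Summing over all centres $v$ and all $e\in N(v)$, we obtain
$$\sum_{v,e}z_vz_eh_e\,c(v,e)\le\Big(\frac14+2\varepsilon\Big)\Sigma,\qquad\text{where}\quad\Sigma=\sum_{v,e}z_vz_eh_ew_e.\tag{7}$$
Since $z(V)\ge\Phi(z)/(2B)$, the centre $*$ alone gives $\Sigma\ge\varepsilon^2n/(8B^3k)$.

*Step 2: a random subset of the offer pays essentially only this cost.* Put $\theta_e=z_eh_e/\xi_e$ on the support, and $\theta_e=0$ elsewhere. We have $z_e/\xi_e\le2B/\varepsilon$, so $\theta_e\le\Theta$ for a constant $\Theta=\Theta(\varepsilon,B)$.

Fix $(v,A)$ with $z_v>0$. For $\kappa\le1/\Theta$, let $Q_\kappa$ contain each $e\in A$ independently with probability $\kappa\theta_e$. Put $b_u=\theta(A\cap N(u))$. Then $\Pr[u\in N(Q_\kappa)]\le\kappa b_u$. Separating the common neighbours of $u$ and $u'$ from the others also gives
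$$\Pr[u,u'\in N(Q_\kappa)]\le\kappa\,\theta(A\cap N(u)\cap N(u'))+\min(1,\kappa b_u)\min(1,\kappa b_{u'}).$$
The terms of $c(N(Q_\kappa))$ involving $C_v$ total at most $2\sum_{u\in C_v}z_ut_u\le8B^2$. Hence
$$\mathbb E\,c(N(Q_\kappa))\le\kappa\sum_{e\in A}\theta_ec(v,e)+8B^2+2B\sum_uz_u\min(1,\kappa^2b_u^2).$$

Integrate against $d\kappa/\kappa^2$ over $[1/(\Theta\ell),1/\Theta]$. The first term becomes $\ln\ell\cdot\sum_{e\in A}\theta_ec(v,e)$. The other two total at most $16B^2\Theta\ell$, because
$$\int_0^\infty\min(1,\kappa^2b^2)\frac{d\kappa}{\kappa^2}=2b\qquad\text{and}\qquad\sum_uz_ub_u=\sum_{e\in A}\theta_eD_e\le2B\Theta\ell.$$
The same integral of $\mathbb E\,w(Q_\kappa)$ equals $\ln\ell\cdot\sum_{e\in A}\theta_ew_e$. So $A$ contains a cheap set whenever $z_v>0$ and
$$X(v,A):=\frac1\ell\sum_{e\in A}\theta_e\big[(\tfrac14+3\varepsilon)w_e-c(v,e)\big]>\frac{16B^2\Theta}{\ln\ell}.\tag{8}$$

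*Step 3: condition (8) holds with constant probability.* Let $X'=(z_v/\xi_v)X(v,A)$. With equality in (5), inequality (7) would give
$$\mathbb EX'\ge\frac{\varepsilon k\Sigma}{3n}\ge c_0:=\frac{\varepsilon^3}{24B^3}.$$
Each summand in (8), multiplied by $z_v/\xi_v$, has absolute value at most some $C_0(\varepsilon,B)\ge1$. Put $\rho=c_0/(4C_0)$.

With deficit at most $\rho$ we still have $\mathbb EX'\ge c_0/2$, and always $X'\le C_0$. Thus $X'\ge c_0/4$ with probability at least $\rho$. On this event $z_v>0$ and $X(v,A)\ge c_0\varepsilon/(8B)$. This implies (8) once $\ell$ is large. ∎

Fix these values of $\ell$ and $\rho$. Put $m=\lceil20B^2n/(\rho k)\rceil$ and $\Lambda=21B^2/\rho$, so that $m\le\Lambda n/k$.

**Rounding procedure.** Start with $I=\emptyset$ and $z_e=s_e\xi_e$. Process $m$ independent, identically distributed offers with sets $A_1,\dots,A_m$. For each offer, stabilize $z$ and look for a cheap subset $Q$ such that
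$$I\cup Q\text{ is feasible}\qquad\text{and}\qquad g(Q\mid I)\ge(1-\varepsilon)w(Q).\tag{9}$$
If there is one, add it to $I$ and zero $z$ on $N(Q)$.

The output is always feasible and satisfies $g(I)\ge(1-\varepsilon)w(I)$. There is never an edge between $I$ and the support of $z$.

Call offer $a$ *spoiled* if (9) fails for some nonempty $Q\subseteq A_a$ and some feasible $I\subseteq\bigcup_{b\ne a}A_b$ with no edge between $Q$ and $I$. By symmetry, the probability $p_{\rm sp}$ of this event does not depend on $a$.

**Lemma 9.** Suppose the deficit is at most $\rho$ and $x(E\setminus V)\le\varepsilon n/B^2$. Then (3) fails with probability at most $1/4+p_{\rm sp}/\rho$.

*Proof.* The initial potential is at least $(1-3\varepsilon)\omega/k$. If $\Phi$ ever falls below $\varepsilon n/k$, then $(1/4+6\varepsilon)w(I)\ge(1-4\varepsilon)\omega/k$, which gives (3). We also get (3) if $|I|$ ever reaches $4B^2n/k$.

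Call a step *active* if neither has happened yet. At most $5B^2n/k$ active steps accept a set. By Lemma 8, each step is active and accepts with probability at least $\rho\Pr[\text{active}]-p_{\rm sp}$. If (3) fails, all steps are active. Summing over the steps gives
$$m\big(\rho\Pr[\text{(3) fails}]-p_{\rm sp}\big)\le5B^2n/k.\qquad∎$$

### 3.4 Bounding the probability of a spoiled offer

Let $L\ge\ell$ be a constant chosen later, and put $q=\ell/L$. A *piece* is a pair $(v,P)$, where $v$ is a centre and $P\subseteq N(v)$ has size $L$ or is empty.

For a distribution $\mu$ on pieces, let $\mu_{ve}$ be the probability that the centre is $v$ and $e\in P$. Put
$$\hat\mu_{ve}=\frac{Lx_vx_e}{3kn},\qquad\chi=\sum_v\sum_{e\in N(v)}|\mu_{ve}-\hat\mu_{ve}|.$$
To make an offer, draw a piece, take a uniformly random $\ell$-subset if the piece is nonempty, and keep each $e$ in it with probability $\min(1,\hat\mu_{ve}/\mu_{ve})$. This satisfies (5), with deficit at most $\chi$.

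Let $P_1,\dots,P_m$ be the pieces behind the $m$ offers. For $T\subseteq[m]$, put $Y^T=\bigcup_{a\in T}P_a$. Define two backgrounds as follows.

- Let $H_i^T=F_i\cup(Y^T\cap E_i)$.
- Call $a\in T$ *$i$-entangled in $T$* if $P_a\cap E_i$ is dependent in $M_i/H_i^{T-a}$. Let $F_i^T$ be the union of $F_i$ and the sets $P_a\cap E_i$ for all such $a$.

Entanglement is preserved when $T$ grows. Moreover,
$$F_i^{T-b}=F_i^T\qquad\text{if $b$ is not $i$-entangled in $T$}.\tag{10}$$
Indeed, the elements of $P_b\cap E_i$ then occur in no other piece indexed by $T$, and they are coloops of $M_i/F_i$ restricted to $Y^T\cap E_i$.

For a background $S$, define the total rank loss
$$\delta(P\mid S)=\sum_i\big(|P\cap E_i|-r_i(P\cap E_i\mid S_i)\big).$$
From now on let $T=[m-1]$, and put
$$\alpha=\mathbb E\,\delta(P_m\mid H^T),\qquad\beta=\mathbb E\big[\delta(P_m\mid F^T)+w(P_m)-g(P_m\mid Y^T)\big].$$
By symmetry, each index is entangled in at most $\alpha$ matroids in expectation. Therefore
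$$\mathbb E\|F^T\|\le\|F\|+mL\alpha.\tag{11}$$

For $F'\supseteq F$, call a triple $(i,e,u)$ *new* if $e,u$ lie in a common light class of $M_i/F_i'$ but in no common class of $M_i/F_i$. Let $\Psi(F,F')$ be the sum of $x_ex_u$ over the new triples, and put $\psi=\mathbb E\,\Psi(F,F^{[m-2]})$.

**Lemma 10.**
$$p_{\rm sp}\le\frac\beta\varepsilon+\frac{2\ell}{\varepsilon n}\mathbb E\|F^T\|+\frac{m\ell^2}{n^2}\psi+(\ell+2)q^3\alpha.$$

*Proof.* Consider offer $m$. Except with probability $\beta/\varepsilon$, we have $\delta(P_m\mid F^T)=0$ and $g(P_m\mid Y^T)\ge w(P_m)-\varepsilon$. Assume both. For nonempty $Q\subseteq P_m$ and $I\subseteq Y^T$,
$$g(Q\mid I)\ge g(P_m\mid Y^T)-w(P_m\setminus Q)\ge(1-\varepsilon)w(Q).$$

It remains to check feasibility. By (4) and (6), $A_m$ contains no $F^T$-bad element, except with probability $2\ell\,\mathbb E\|F^T\|/(\varepsilon n)$.

Fix $i$ and work in $M'=M_i/F_i^T$. Put $P=P_m\cap E_i$ and $A=A_m\cap E_i$. Let $Z$ be the union of the sets $P_b\cap E_i$ over those $b\in T$ that are not $i$-entangled in $T$. Let $R\subseteq Z$ be the corresponding union of the sets $A_b\cap E_i$.

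Both $P$ and $Z$ are independent in $M'$. Let $d_i$ be the nullity of $P$ in $M'/Z$, so that $\sum_id_i=\delta(P_m\mid H^T)$. Given the pieces, $A$ and $R$ are stochastically independent, and each contains any specified $j$ elements with probability at most $q^j$. We exclude three events.

**(a) The set $A\setminus\operatorname{cl}(R)$ is dependent in $M'/R$.** Extend $P$ to a basis of $P\cup Z$. Let $Z'$ consist of the elements of $Z$ that were not added, so $|Z'|=d_i$. The nullity of $P$ in $M'/R$ is at most $j=|R\cap Z'|$.

In a loopless matroid of nullity at most $j$, every dependent set contains one of at most $j^2$ fixed pairs. Indeed, it contains an element outside a fixed basis, and then a second element outside a fixed basis through the first. So, given the pieces, (a) has probability at most
$$q^2\,\mathbb E|R\cap Z'|^2\le q^2(d_iq+d_i^2q^2)\le(\ell+1)q^3d_i.$$

**(b) Some $e\in A\cap\operatorname{cl}(R)$ is spanned by no single element of $R$.** At most $d_i$ elements of $P$ are spanned by $Z$, and each has a unique minimal spanning subset of $Z$. For (b), this subset must have at least two elements and lie in $R$. Given the pieces, the probability is at most $q^3d_i$.

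**(c) Some $e\in A$ and $u\in R$ form a new triple $(i,e,u)$ for $F^T$.** Say $u\in A_b$. By (10), the triple is also new for $F^{T-b}$. This background is independent of $A_b$ and $A_m$, and is distributed as $F^{[m-2]}$. By (6), the probability that (c) occurs for any $i$ is at most $m(\ell/n)^2\psi$.

Suppose that none of the excluded events occurs, and take $Q$ and $I$ as in the definition of a spoiled offer. Each $e\in Q\cap\operatorname{cl}(R)$ lies in the same class of $M'$ as some $u\in R$. That class is light and the triple is not new. Hence $e\sim u$, and so $u\notin I$. Distinct $e$ give distinct $u$, since $P$ is independent.

Replacing each such $e$ by its $u$ preserves the size and rank of $(Q\cap E_i)\cup(I\cap R)$. The result is a subset of the independent set $(A\setminus\operatorname{cl}(R))\cup R$. Hence $Q\cap E_i$ is independent in $M_i/(F_i^T\cup(I\cap R))$. The contracted set contains $I\cap E_i$, so $(I\cup Q)\cap E_i$ is independent in $M_i$.

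Adding the excluded probabilities proves the lemma. ∎

### 3.5 Learning the distribution

The quantities $\alpha$ and $\beta$ measure how a piece drawn from $\mu$ interacts with other pieces drawn from the same $\mu$. We control them with online gradient descent [17], in the following standard form.

> Let $\mathcal P\subseteq[0,1]^d$ be a rational polytope with a polynomial-time separation oracle. A deterministic polynomial-time *learner* plays points $y_1,\dots,y_\tau\in\mathcal P$. After playing $y_t$, it receives an arbitrary loss vector $c_t\in[-C,C]^d$. For a suitable $\tau=\operatorname{poly}(d,C)$, it guarantees $\frac1\tau\sum_t\langle c_t,y_t-y\rangle\le1$ for every $y\in\mathcal P$.

This applies to the simplex of distributions on pieces. It also applies to $\mathcal X$, where separation is submodular minimization. Let $J$ be a constant chosen later, and put $K=\lceil\sqrt k\rceil$.

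**Algorithm.** Run an outer learner on $\mathcal X$. For each point $x$ it plays, start with the empty background $F$ and perform $J$ stages. In each stage, build the graph for $(x,F)$ and run a fresh inner learner on distributions of pieces. All inner learners use the same number of *rounds*. A round with distribution $\mu$ has three steps.

1. Draw $m$ pieces and their offers. Run the rounding procedure and record its output.
2. Put $\sigma_{ve}=\operatorname{sign}(\mu_{ve}-\hat\mu_{ve})$. Give the inner learner the loss whose entry at the piece $(v,P)$ is
$$\delta(P\mid H^T)+K\Big[\delta(P\mid F^T)+w(P)-g(P\mid Y^T)+\sum_{e\in P}\sigma_{ve}\Big].$$
3. Record the vector $\phi$ given by $\phi_e=-\frac{KL}{3kn}\sum_{v:\,e\in N(v)}x_v\sigma_{ve}$.

At the end of a stage, choose one of its rounds uniformly at random and replace $F$ by that round's $F^{[m-2]}$. After the $J$ stages, give the outer learner the average of their vectors $\phi$ as its loss. Finally, return the heaviest recorded output.

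There are at most $(|E|+1)^{L+1}$ pieces. So the running time is polynomial, with degree depending only on $L$.

**A comparison distribution.** Fix a stage, and let $n_v=|\mathcal O\cap N(v)|$. Define $\mu^*$ as follows. Choose each centre $v$ having $n_v\ge L$ with probability $x_vn_v/(3kn)$, and take a uniformly random $L$-subset of $\mathcal O\cap N(v)$. These probabilities sum to at most one. Put the remainder on an empty piece.

Under $\mu^*$, each $o\in\mathcal O$ occurs with probability at most $L/n$. Apply (2) to each $r_i$ and to $g$, using that $\mathcal O$ is full. For every background $S$ and every set $Y$ this gives
$$\mathbb E_{\mu^*}\,\delta(P\mid S)\le\frac Ln\|S\|,\qquad\mathbb E_{\mu^*}\big[w(P)-g(P\mid Y)\big]\le\frac Lnw(Y).\tag{12}$$

Also $\mu^*_{ve}=Lx_v\mathbf 1_{\mathcal O}(e)/(3kn)$, except at centres with $n_v<L$. These exceptions cause a total error of at most $L^2/k$. Consequently, in every round,
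$$K\sum_{v,e}\sigma_{ve}(\mu_{ve}-\mu^*_{ve})\ge K\chi-\langle\phi,x-\mathbf 1_{\mathcal O}\rangle-\frac{KL^2}k.\tag{13}$$

**Averaging.** Let a bar denote expectation over the execution and over a uniformly random round of it. Compare each inner learner with its $\mu^*$, and compare the outer learner with $\mathbf 1_{\mathcal O}$. We have $\|H^T\|\le\|F\|+kmL$ and $w(Y^T)\le B^2mL$. So (12) and (13) give
$$\bar\alpha+K(\bar\beta+\bar\chi)\le\frac Ln\Big(\overline{\|F\|}+kmL\Big)+\frac{KL}n\Big(\overline{\|F^T\|}+B^2mL\Big)+\frac{KL^2}k+2.$$
Summing (11) over the stages shows that $\overline{\|F\|}\le\overline{\|F^T\|}\le(J+1)mL\bar\alpha$. Since $m\le\Lambda n/k$,
$$\bar\alpha+K(\bar\beta+\bar\chi)\le\Lambda L^2+2+O(k^{-1/2})(1+\bar\alpha).$$
Here and below, the implied constants depend only on $\varepsilon,B,L,J$. For large $k$ it follows that
$$\bar\alpha\le2\Lambda L^2,\qquad\bar\beta+\bar\chi=O(k^{-1/2}),\qquad\overline{\|F^T\|}=O(n/k).\tag{14}$$

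It remains to bound $\bar\psi$. Fix $x$ and its increasing sequence of backgrounds. Under contraction, a class either turns entirely into loops or stays within one class. So each triple is new at most once, and for each $i$ the light classes along the sequence form a laminar family.

The maximal members of this family are disjoint, and each has mass at most $1+\varepsilon$. Hence the values of $\Psi$ over the $J$ updates sum to at most $(1+\varepsilon)\sum_ix(E_i)\le2kn$. Each update uses a uniformly random round, so
$$\bar\psi\le2kn/J.$$

**Conclusion.** Lemma 10 now gives
$$\bar p_{\rm sp}\le\frac{2\Lambda\ell^2}J+\frac{2\Lambda(\ell+2)\ell^3}L+O(k^{-1/2}).$$
The constants $\rho,\ell,\Lambda$ depend only on $\varepsilon$ and $B$. Choose $L$ and $J$, and then $k$, large enough that $\bar p_{\rm sp}\le\rho/8$.

By (4), $x(E\setminus V)\le2\|F\|/\varepsilon+n/k$. So (14) and Markov's inequality show that a random round satisfies the hypotheses of Lemma 9 with probability $1-O(k^{-1/2})$. Its output therefore fails (3) with probability at most $1/4+1/8+O(k^{-1/2})\le1/2$. The heaviest recorded output is at least as good.

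This proves Proposition 7, and with it Theorem 2. ∎
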